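\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CKM}{\textsf{CKM}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\pen}{\mathsf{pen}}
\newcommand{\cnt}{\mathsf{cnt}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\load}{\mathsf{load}}
\newcommand{\gap}{\mathsf{gap}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newenvironment{properties}{\begin{enumerate}[label=\normalfont(\alph*),itemsep=0pt,topsep=3pt]}{\end{enumerate}}

\title{Capacitated $k$-Median: Logarithmic Dependence on the Violation,\\ and a True Constant Approximation for Uniform Capacities}
\author{Claude}
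\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Capacitated $k$-Median problem. Demirci and Li [ICALP'16] gave an $O(1/\eps^5)$-approximation that exceeds the capacities by a factor of $1+\eps$ and runs in time $n^{O(1/\eps)}$. We improve the ratio to $O(\log(1/\eps))$, for arbitrary hard capacities, with a polynomial running time that does not depend on $\eps$. The same ratio holds if we instead respect the capacities and open $(1+\eps)k$ facilities.

For uniform capacities we remove the violation altogether. We give a polynomial-time constant-factor approximation that opens at most $k$ facilities and respects every capacity. The best previous ratio was $O(\log k)$.
\end{abstract}

\section{Introduction}

An instance of the capacitated $k$-median problem (\CKM) consists of a set $F$ of facilities with capacities $u_i\in\Z_{>0}$, a set $C$ of $n$ clients, a metric $d$ on $F\cup C$, and an integer $k$. A solution opens at most $k$ facilities and assigns the clients to them, at most $u_i$ clients to facility $i$. It costs the sum of the distances from the clients to their facilities, and $\OPT$ denotes the least cost. The instance is \emph{uniform} if all capacities are equal. Capacities are \emph{hard}: a facility can be opened only once. The \emph{soft} version reduces to this one by copying facilities.

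Without capacities, constant ratios have been known since the work of Charikar et al.\ \cite{CGTS}. With capacities, the best ratio that violates no constraint is $O(\log k)$, obtained by tree embedding \cite{ABM}. This has remained so even for uniform soft capacities; see \cite{CMD,DaiLi,Vak} for recent accounts.

Constant ratios have required a violation. The basic LP gives them if one opens $2k$ facilities \cite{ABGL} or exceeds the capacities by a factor of $3+\eps$ \cite{BFRS}, and it cannot give a violation below $2$. With stronger relaxations, Li obtained constant ratios using $(1+\eps)k$ facilities, first for uniform capacities \cite{Li15} and then for general soft capacities \cite{Li16}. For capacity violation $1+\eps$, Byrka et al.\ \cite{BRU} obtained $O(1/\eps^2)$ in the uniform case, and Demirci and Li \cite{DL} obtained $O(1/\eps^5)$ in general, in time $n^{O(1/\eps)}$.

Two recent papers are closest to ours. Dai and Li \cite{DaiLi} reduced the time to $\mathrm{poly}(n,1/\eps)$, with ratio $O(1/\eps^6)$ for capacity violation and $O(1/\eps^5)$ for cardinality violation. Cheng, Mo and Ding \cite{CMD} open $(1+\eps)k$ facilities. They obtain ratios independent of $\eps$ in bounded doubling dimension, and $O(\log(1/\eps))$ for uniform capacities in general metrics.

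\subsection{Our Results}

\begin{theorem}\label{thm:general}
Given a \CKM{} instance and $\eps\in(0,1]$, a randomized algorithm finds a solution of cost $O(\log(2/\eps))\cdot\OPT$ that opens at most $k$ facilities and assigns at most $\lceil(1+\eps)u_i\rceil$ clients to facility $i$. It also finds a solution with the same cost bound that respects the capacities and opens at most $(1+\eps)k$ facilities. Its expected running time is polynomial in the size of the instance, independently of $\eps$.
\end{theorem}

The ceiling comes from making a fractional assignment integral. It is implicit in \cite{DL} and explicit in \cite{DaiLi}.

\begin{theorem}\label{thm:uniform}
Uniform \CKM{} has a deterministic polynomial-time $O(1)$-approximation that opens at most $k$ facilities and respects all capacities.
\end{theorem}

The constant is very large and we do not optimize it. The statement one would most want is a constant ratio with no violation for arbitrary capacities. We do not prove it, and it remains open.

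\smallskip\noindent{\bf Our Techniques.}
For Theorem~\ref{thm:general}, we use the tree embedding of \cite{FRT} only on clusters of $O(1/\eps)$ representatives. We form the clusters by the random partition of \cite{CKR} with local radii, in the spirit of \cite{ABN}. Local solutions come from dynamic programming on trees, as in \cite{ABM,DaiLi}. Following \cite{DL}, we absorb rounding errors in a nearby group of $\Omega(1/\eps)$ facilities. The new point is that this repair loses only an absolute constant.

For Theorem~\ref{thm:uniform}, we measure demand in units of the capacity, so that the task is to round a real vector to an integer vector in earth mover distance. Call the fractional part of the demand \emph{light} if it can be routed cheaply inside every ball. We show that where it is light, the obvious rounding is nearly optimal. The proof is inspired by the ball construction for Ginzburg--Landau vortices \cite{Jer,San}. To make the demand light, we contract the regions where a candidate flow is heavy, growing moats in the manner of Goemans and Williamson \cite{GW}. Each part of the flow pays for a bounded number of contractions, so the loss does not grow with the number of scales. If the result is not light, we obtain a valid inequality that the candidate violates. What remains is essentially uncapacitated, and we handle it by local search \cite{AGK,GT,KPR} and Lagrangian relaxation \cite{JV}.

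\smallskip\noindent{\bf Organization.}
Section~\ref{sec:prelim} fixes the framework, and Section~\ref{sec:general} proves Theorem~\ref{thm:general}. Section~\ref{sec:signed} reformulates the uniform problem and states our main rounding theorem, which Sections~\ref{sec:atoms} and~\ref{sec:local} prove. Section~\ref{sec:final} deduces Theorem~\ref{thm:uniform}.

\section{The Basic LP and the Round-or-Cut Framework}\label{sec:prelim}

We write $a(S)=\sum_{i\in S}a_i$, and $B(v,r)$ for a closed ball. The basic LP minimizes $\sum_{i,j}d(i,j)x_{ij}$ subject to
\[
y(F)\le k,\qquad x(F,j)=1,\qquad x(i,C)\le u_iy_i,\qquad 0\le x_{ij}\le y_i\le1 .
\]
Once the open facilities are fixed, a fractional assignment that respects integer capacities can be made integral at no extra cost. So we may move demand fractionally.

We use the round-or-cut method \cite{CFLP,ASS,Li15}, which rests on the following property of the ellipsoid algorithm \cite{GLS}. Let $p^*$ be an unknown rational point of polynomial encoding length. Suppose a polynomial-time procedure, given a query $p$, either succeeds or returns a linear inequality satisfied by $p^*$ and violated by $p$. Then polynomially many queries lead to a success.

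We guess optimum values up to a factor of $2$ by trying polynomially many powers of two and keeping the best outcome.

\section{General Capacities}\label{sec:general}

We assume $\eps\le1/20$ and prove Theorem~\ref{thm:general} with violation $1+10\eps$. Let $m=\lceil20/\eps\rceil$, and guess $\Gamma\in[\OPT,2\OPT]$. (If $\OPT=0$, a small enough $\Gamma>0$ forces the output to cost $0$.) Let $\mathcal P$ be the set of solutions to the basic LP of cost at most $\Gamma$. The unknown point is an optimum integral solution $(x^*,y^*)$, and we may assume that the query $(x,y)$ lies in $\mathcal P$.

\subsection{Representatives, Clusters and Blocks}

Let $d_{\sf av}(j)=\sum_id(i,j)x_{ij}$. Standard filtering \cite[Lemma 3.1 and its proof]{DL} gives a set $R\subseteq C$ of \emph{representatives} at distinct locations, with the following property. Let $v(i)$ be the representative nearest to facility $i$, and let $U_v=\{i:v(i)=v\}$. Then
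\begin{equation}\label{eq:rep}
x(U_v,v)\ge1/2\quad(v\in R),\qquad d(i,v(i))\le d(i,j)+4d_{\sf av}(j)\quad(i\in F,\ j\in C).
\end{equation}
In particular $|R|\le2k$. We write $U(\cdot)$ for unions of the sets $U_v$. Moving $x(U_v,j)$ units from each $j$ to each $v$ costs $O(\Gamma)$ and puts $\alpha_v=x(U_v,C)$ units at $v$.

Suppose for now that $|R|\ge m$. Let $\rho(v)$ be the least radius for which $B(v,\rho(v))$ contains $m$ representatives. The function $\rho$ is positive and $1$-Lipschitz.

\begin{lemma}\label{lem:blocks}
We can randomly partition $R$ into \emph{clusters} $K$ with radii $\rho_K$, group the clusters into \emph{families}, each with a center, and cut each family into a sequence of \emph{blocks}, as follows. Let the parent $p(G)$ of a block $G$ be the previous block of its family, or $G$ itself if it is first. Let $\rho_G=\max_{K\in G}\rho_K$.
\begin{properties}
\item Each cluster $K$ has fewer than $m$ points and diameter at most $\rho_K/2$, and $\rho_K\le\frac43\rho(v)$ for $v\in K$.
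\item Points $v,v'$ lie in different clusters with probability $O(\log m)\,d(v,v')/\rho(v)$.
\item Every point of $K$ is within $5\rho_K$ of the center of its family.
\item Every parent contains at least $m$ representatives, and $\rho_{p(G)}\le6\rho_K$ for all $K\in G$. There are at most $4k/m$ blocks.
\end{properties}
\end{lemma}

\begin{proof}
Pick $\theta\in[\frac18,\frac14]$ uniformly and scan $R$ in random order. Each $c$ takes the unassigned points of $B(c,\theta\rho(c))$ as a cluster of radius $\rho_K=\rho(c)$. This gives (a).

For (b) we may assume $d(v,v')\le\rho(v)/8$. A point $c$ that can take $v$ or $v'$ has $d(c,v)\le\rho(c)/4+\rho(v)/8$, and hence $d(c,v)\le\rho(v)/2$. So there are fewer than $m$ such points, each with $\rho(c)\ge\rho(v)/2$. Sort them by $d(c,\{v,v'\})/\rho(c)$. The $j$-th is the first to take one of $v,v'$, and takes only one, only if it is scanned before the previous $j-1$ and $\theta$ falls in an interval of length $2d(v,v')/\rho(v)$. Summing over $j$ gives (b).

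Now scan $R$ by increasing $\rho$, and make $v'$ a center unless an earlier center is within $4\rho(v')$. Two centers $v,v'$ are then more than $4\max\{\rho(v),\rho(v')\}$ apart. Every $c\in R$ has a center $v(c)$ with $\rho(v(c))\le\rho(c)$ and $d(c,v(c))\le4\rho(c)$.

If the cluster of $c$ meets $B(v,\rho(v))$ for a center $v$, put it in the family of $v$. In this case $d(c,v)\le\frac53\rho(v)$, so $v$ is unique and $\rho(c)\le\frac83\rho(v)$. Also $\rho(c)\ge\rho(v)/2$, since either $v(c)=v$ or $4\rho(v)<\frac53\rho(v)+4\rho(c)$. Put every other cluster in the family of $v(c)$. Property (c) follows in both cases.

Sort each family by $\rho_K$, and end a block as soon as it has $m$ representatives. The first block is always completed, and its radii lie in $[\frac12\rho(v),\frac83\rho(v)]$. At most one block per family is incomplete. This gives (d).
\end{proof}

By \cite{FRT}, for a metric on at most $m$ points one can sample a tree whose distances dominate the metric, are stretched by $O(\log m)$ in expectation, and are at most a constant times its diameter. Sample such a tree for each cluster $K$, and join it to a common root by an edge of length $\rho_K$. Attach each facility $i$ to $v(i)$ by an edge of length $d(i,v(i))$. Call the resulting tree $T$. By (a) and (b), $\E\,d_T(v,v')=O(\log m)\,d(v,v')$ for all $v,v'\in R$.

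Let $c_{ij}=\sum_vx(U_v,j)\,d_T(v,i)$. We have
\[
\E\,d_T(v,i)=O(\log m)\big(d(v,j)+d(j,i)+d(i,v(i))\big),
\]
so \eqref{eq:rep} gives $\E\ip cx=O(\log m)\Gamma$. We resample until $\ip cx\le\Gamma'/10$, where $\Gamma'=O(\log m)\Gamma$.

For a vector $\beta$ of facility loads, let $\cost_K(\beta)$ be the sum, over the edges $e$ of $T$ that belong to $K$, of the length of $e$ times the absolute difference between the totals of $\alpha$ and $\beta$ below $e$. These edges include the facility edges and the edge to the root. Let $\cost_G=\sum_{K\in G}\cost_K$. We use three facts.
\begin{enumerate}[label=(T\arabic*),itemsep=0pt,topsep=3pt]
\item If $(x^\circ,y^\circ)\in\mathcal P$ has loads $\beta_i=x^\circ(i,C)$, then $\sum_K\cost_K(\beta)\le\ip c{x^\circ}$. Indeed, sending $x(U_v,j)x^\circ_{ij}$ units from $v$ to $i$ for all $v,i,j$ moves $\alpha$ to $\beta$.
\item If $\beta$ and $\beta'$ have the same total on each family, then $\beta$ can be moved to $\beta'$ in the metric $d$ at cost $5\sum_K(\cost_K(\beta)+\cost_K(\beta'))$. To see this, let the center of each family play the role of the root.
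\item Adding $a\in\R$ to $\beta_i$, for $i\in U(K)$, increases $\cost_K$ by at most $O(\rho_K)|a|+a\,d(i,v(i))$.
\end{enumerate}

A dynamic program on $T$ minimizes these costs over integer loads, for any given number of open facilities and total load. Its state records those two numbers below each edge.

This also settles the case $|R|<m$. There we let $T$ be a single tree on $R$ with the facilities attached, and compute the cheapest solution on $T$ with at most $k$ facilities and total load $n$. If it costs at most $\Gamma'$, we are done. Otherwise $\ip c{x^*}>\Gamma'$ by (T1), and we have a cut.

\subsection{Constructing Local Solutions}

A \emph{local solution} for a block $G$ is a set $S\subseteq U(G)$ with integer loads $0\le\beta_i\le u_i$ on $S$. For each value of $|S|$ and each total load at most $n$, compute a cheapest one, and keep it if $\cost_G(\beta)\le\Gamma'$.

Let $\mathcal P_0$ consist of the points of $\mathcal P$ with $\ip c{x^\circ}\ge\Gamma'$. Let $\mathcal P_1$ consist of the points with $\ip c{x^\circ}\le\Gamma'$ for which every block has a distribution on its kept local solutions such that
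\[
\E|S|=y^\circ(U(G)),\qquad \E\,\beta(U(G))=x^\circ(U(G),C),\qquad \textstyle\sum_G\E\,\cost_G(\beta)\le\Gamma'.
\]
By (T1), $(x^*,y^*)\in\mathcal P_0\cup\mathcal P_1$. The convex hull of this union is a projection of a polynomial-size LP. If $(x,y)$ is outside the hull, duality gives a cut.

Otherwise $(x,y)$ is a convex combination of a point of $\mathcal P_0$, with weight at most $1/10$, and a point $(x^1,y^1)\in\mathcal P_1$. Then $y^1(U_v)\ge x^1(U_v,v)\ge2/5$ for every $v$. Put $q_G=x^1(U(G),C)$ and $y_G=y^1(U(G))$. Every parent block has $y_G\ge8/\eps$.

We next make the total load of each block exactly $q_G$. An \emph{outcome} for $G$ consists of openings $\hat y\in[0,1]^{U(G)}$, loads $0\le\beta_i\le u_i\hat y_i$ of total $q_G$, and a number called its \emph{price}.

\begin{lemma}\label{lem:outcomes}
We can find for every block a distribution on outcomes with $\E\,\hat y(U(G))=y_G$, such that the expected prices sum to $O(\Gamma')$. Every outcome has price $O(\Gamma')$, has at most two fractional openings, and satisfies
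\[
\cost_G(\beta)=O(\mathrm{price}),\qquad \sum_{K\in G}\sum_{i\in U(K)}\rho_K(1-\hat y_i)\beta_i\le\mathrm{price}.
\]
\end{lemma}

\begin{proof}
Write the distribution of $G$ as a mixture of distributions on at most two local solutions, each with mean load $q_G$. A single solution is an outcome, and its price is its cost.

Consider a pair $(S^-,\beta^-),(S^+,\beta^+)$ with probabilities $a,b$, whose total loads are $q_G-bQ$ and $q_G+aQ$ for some $Q>0$. Let $g_i=\max\{\beta^+_i-\beta^-_i,0\}$. Choose $\sigma_i\in[0,1]$ so that $\sum_i\sigma_ig_i=Q$, and so that for every cluster
\[
\textstyle\sum_{i\in U(K)}\sigma_ig_i\le|\beta^+(U(K))-\beta^-(U(K))|.
\]
In the first solution, add load $b\sigma_ig_i$ to each $i$, and open each $i\in S^+\setminus S^-$ to the extent $b\sigma_i$. In the second, remove load $a\sigma_ig_i$ from each $i$, and lower the opening of each $i\in S^+\setminus S^-$ by $a\sigma_i$. Both now have total load $q_G$, and the expected total opening is unchanged.

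The price of each is its old cost plus $\sum_i(\rho_K+d(i,v(i)))\,|\text{change of }\beta_i|$, where $i\in U(K)$. The root edges and facility edges show that
\[
\textstyle\sum_i(\rho_K+d(i,v(i)))\sigma_ig_i\le2\cost_G(\beta^+)+\cost_G(\beta^-).
\]
This sum enters the expected price with coefficient $2ab$. So the expected price is at most a constant times the expected old cost, and each price is $O(\Gamma')$.

In each outcome, now vary the openings on $S^+\setminus S^-$, keeping $\beta_i=\hat y_i\beta_i^+$ there and fixing the total opening and total load. The price is linear in these variables. A vertex that minimizes it has at most two fractional openings. Finally, $\cost_G(\beta)=O(\mathrm{price})$ by (T3), and $(1-\hat y_i)\beta_i$ is at most the change of $\beta_i$.
\end{proof}

\subsection{Rounding Algorithm}

We use the following selection step. Suppose each outcome has a \emph{count} and a \emph{charge}. Suppose the expected counts sum to at most $k$, the expected charges sum to $O(\Gamma')$, and every charge is $O(\Gamma')$. Take a basic solution of the LP that minimizes the total charge subject to total count at most $k$. It splits at most one block between two outcomes, and there we take the smaller count. This selects one outcome per block, with total count at most $k$ and total charge $O(\Gamma')$.

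For cardinality violation, let the count be $\hat y(U(G))$ and the charge be the price. Open every facility with $\hat y_i>0$. This opens at most $k+8k/m\le(1+\eps)k$ facilities. Routing the clients by $x^1$ and applying (T1) and (T2) gives cost $O(\Gamma')$.

For capacity violation we also open every facility with $\hat y_i>0$, but we then close some. In each outcome of $G$ we list \emph{candidates} for closing, each with a weight in $[0,1]$ and a closing cost.
\begin{itemize}[itemsep=0pt,topsep=3pt]
\item A fractional facility $i\in U(K)$ with $\beta_i\le\eps q_{p(G)}$ is a \emph{small} candidate, of weight $1-\hat y_i$ and cost $\rho_K\beta_i$. Any other fractional facility creates a \emph{debt} of $1-\hat y_i$.
\item Let $Y_G\le4$ be the expected total debt of the blocks whose parent is $G$. If $G$ is a parent, let $S^\circ=\{i:\hat y_i=1\}$ and $M_G=\E\lfloor\eps|S^\circ|\rfloor\ge\eps(y_G-2)-1\ge4$. The $\lfloor\eps|S^\circ|\rfloor$ least loaded members of $S^\circ$ are \emph{light} candidates, each of weight $Y_G/M_G$ and cost $\rho_G\beta_i$.
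\end{itemize}
The weighted cost of the small candidates is at most the price. That of the light candidates is at most $\eps q_G\rho_GY_G$. A facility that creates a debt has load above $\eps q_{p(G)}$. So by Lemmas~\ref{lem:blocks}(d) and~\ref{lem:outcomes}, $\eps q_G\rho_GY_G$ is at most $6$ times the total expected price of the blocks whose parent is $G$.

Let the count of an outcome be its number of open facilities minus the weight of its candidates. Let its charge be its price plus their weighted cost. The light candidates cancel the debts in expectation, so the expected counts sum to $\sum_Gy_G\le k$. Apply the selection step. If it opens $k+e$ facilities with $e>0$, the candidates have total weight at least $e$. So there are at least $e$ candidates, and the $e$ cheapest cost $O(\Gamma')$ together. We close these.

Process the blocks of each family from last to first. In $G$, first spread the load of the closed light candidates over the rest of $S^\circ$, in proportion to current loads. Then spread the load of the closed small candidates in the same way over the open facilities of $p(G)$.

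By induction, the loads of $G$ have been multiplied by a common factor of at most $1+4\eps\le2$ when we reach it. This is because it has received the loads of at most two small candidates, each at most $2\eps q_G$. Closing light candidates adds a factor of at most $1/(1-\eps)$. In a first block, closing its own small candidates adds a factor of at most $1/(1-2\eps)$. So no load grows by more than a factor of $1+10\eps$.

By (T3) and Lemma~\ref{lem:blocks}(d), the spreading at most doubles the cost on facility edges, and adds a constant times the closing costs elsewhere. The total load of each family is preserved. So (T1) and (T2) again give cost $O(\Gamma')$, which proves Theorem~\ref{thm:general}.

\section{Uniform Capacities: Signed Solutions and Light Vectors}\label{sec:signed}

\subsection{Signed Solutions}

Let $u$ be the common capacity and $V$ the set of locations in $F\cup C$. Let $w_v$ be the number of clients at $v$ divided by $u$. From now on ``Lipschitz'' means $1$-Lipschitz. For $\nu\in\R^V$ let
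\[
\|\nu\|=\sup\{\ip\phi\nu:\ \phi\ge0\text{ is Lipschitz}\}.
\]
By duality, this is the least cost of moving the positive part of $\nu$ into the negative part, viewed as capacities. It is subadditive and monotone.

For $z\in\Z^V$ let $\cost(z)=\|w-z\|$. If $z\ge0$, then $u\cdot\cost(z)$ is the assignment cost with $z_v$ facilities at each $v$. We allow negative entries, and we allow facilities anywhere in $V$. The next two lemmas undo both relaxations.

\begin{lemma}\label{lem:sign}
Given $z\in\Z^V$ of finite cost, we can find $z'\in\Z_{\ge0}^V$ with $z'(V)=z(V)$ and $\cost(z')\le2\cost(z)$.
\end{lemma}

\begin{proof}
An optimum transport moves $w+z^-$ into $z^+$, so it contains a fractional matching of the units of $z^-$ to units of $z^+$. Take an integral matching of no larger cost and cancel the matched pairs.
\end{proof}

The next lemma is the kind of statement behind greedy deletion \cite{AGGN,CMD}. It also gives the reduction from hard to soft capacities of \cite{Li15}.

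\begin{lemma}\label{lem:delete}
Let $S$ and $O$ be multisets of locations of finite cost, with $|S|>|O|$. For any integer $0\le e\le|S|-|O|$, we can delete $e$ members of $S$ and increase its cost by at most $\frac{2e}{|S|-|O|}\cost(O)$.
\end{lemma}

\begin{proof}
Let $s_j$ and $o_j$ serve client $j$ in optimum assignments to $S$ and $O$. Let $\pi:O\to S$ be an injection of least total length. Call $j$ \emph{settled} if it is currently assigned to $\pi(o_j)$.

We empty the facilities outside $\pi(O)$ one client at a time. Move the client $j$ to $\pi(o_j)$. If that facility now has $u+1$ clients, one of them is unsettled; move it in the same way, and continue. Each client moves at most once overall.

One such chain $j_1,\dots,j_p$ starts outside $\pi(O)$ and has $s_{j_{i+1}}=\pi(o_{j_i})$. It is an alternating walk for $\pi$, so it splits into an alternating path and alternating cycles. The optimality of $\pi$ gives $\sum_id(o_{j_i},\pi(o_{j_i}))\le\sum_id(o_{j_i},s_{j_i})$. By the triangle inequality, the chain increases the assignment cost by at most $2\sum_id(j_i,o_{j_i})$.

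The chains move disjoint sets of clients, and each changes the load only at its two ends. So any subfamily of them respects the capacities. Delete the $e$ facilities outside $\pi(O)$ whose chains are cheapest.
\end{proof}

A \emph{solution} is a triple $(z,f,s)$ with the following parts: $z\in\Z^V$, a \emph{waste} vector $s\in\R^V_{\ge0}$, and capacities $f\ge0$ on the pairs of $V$ (called edges) within which $w+s-z$ can be routed. Thus $\cost(z)$ is the least value of $\ip df$, and for every $\psi\in\R^V$,
\begin{equation}\label{eq:flow}
|\ip\psi{w+s-z}|\le\sum_{e=ab}f_e|\psi(a)-\psi(b)| .
\end{equation}

Fix the constants
\[
\zeta=1/512,\qquad\zeta_1=\zeta/64,\qquad\gamma=\zeta_1/192,\qquad\eta=\gamma/250 .
\]
Our main rounding theorem treats queries whose waste is thinly spread, except at isolated points.

\begin{theorem}\label{thm:core}
There is an absolute constant $C_0\ge1$ with the following property. Let $(V,d)$ be a finite metric, $w\in\mathbb Q^V$ and $\lambda>0$. Let $I\subseteq V$ be a set of points, each at distance at least $\lambda$ from all other points, with penalties $\beta_v\ge0$. For $v\in I$ let $\kappa_v=\lceil w_v-\zeta\rceil$, and define
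\[
\pen(z)=\sum_{v\in I:\,z_v\le\kappa_v}\beta_v,\qquad \cnt(z)=\sum_{v\notin I}z_v+\sum_{v\in I}\min\{z_v,\kappa_v+1\}.
\]
We are given $x\ge0$ on the edges and $\bar s\ge0$ on $V\setminus I$, with $\bar s(B(v,\lambda)\setminus I)\le\eta$ for all $v\notin I$. In polynomial time we can find one of the following.
\begin{enumerate}[label=\normalfont(\roman*),itemsep=0pt,topsep=3pt]
\item A linear inequality in $(f,s|_{V\setminus I})$ that every solution satisfies and $(x,\bar s)$ violates.
\item A vector $z\in\Z^V$ with $z\ge\kappa$ on $I$, and an affine function $\Phi$ of $(f,s|_{V\setminus I})$ with $\Phi(x,\bar s)\le C_0\ip dx$, such that every solution $(z^*,f,s)$ satisfies
\[
\lambda z(V)+\cost(z)+\pen(z)\le\lambda\big(\cnt(z^*)+\tfrac12\big)+2\pen(z^*)+\Phi(f,s).
\]
\end{enumerate}
\end{theorem}

\subsection{Light Vectors}

Let $t=10^{-7}\lambda$. The \emph{scales} are the numbers $t/32^i$ for $i\ge0$. Let $X$ be a finite pseudo-metric space.

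A \emph{cap} $h$ assigns to each point of $X$ a scale or $0$, and we define
\[
N_h(\nu)=\max\{\ip\psi\nu:\ 0\le\psi\le h,\ \psi\text{ Lipschitz}\}.
\]
A \emph{$\rho$-bump at $v$} is a Lipschitz function $X\to[0,\rho]$ that vanishes outside $B(v,5\rho)$. A vector $\mu$ is \emph{$h$-light} if $\ip\psi\mu\le\zeta\rho$ for every $v$, every scale $\rho\le h(v)$ and every $\rho$-bump $\psi$ at $v$. This condition is one-sided: $-\mu$ need not be $h$-light.

Suppose $\mu$ is $h$-light. Let $\psi_1,\psi_2,\dots$ be $L$-Lipschitz with $L\ge1$, where $\psi_i$ takes values in $[0,\rho_i]$, vanishes outside $B(v_i,5\rho_i)$, and $\rho_i\le h(v_i)$. Then
\begin{equation}\label{eq:max}
\ip{\max_i\psi_i}\mu\le\frac L8\sum_i\rho_i .
\end{equation}
Indeed, $\max_{j\le i}\psi_j-\max_{j<i}\psi_j$ is $2L$-Lipschitz and lies between $0$ and $\psi_i$. So it is $2L$ times a $\rho$-bump at $v_i$, where $\rho<32\rho_i$ is the least scale that is at least $\rho_i$.

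The following lemma says that a light vector cannot help much in routing an integer vector.

\begin{lemma}\label{lem:light}
If $\mu$ is $h$-light and $\Delta\in\Z^X$, then $N_h(\Delta)\le2N_h(\Delta-\mu)$.
\end{lemma}

\begin{proof}
Let $M=N_h(\Delta)$. Add a ground node $g$, with arcs $(v,g)$ of cost $h(v)$ and $(g,v)$ of cost $0$. Give each arc $(v,v')$ cost $d(v,v')$. By duality, $M$ is the least cost of a flow with supplies $\Delta$ on $X$. Fix an integral optimum flow. Among the functions attaining $N_h(\Delta)$, take $\psi$ with the least sum, and put $\psi(g)=0$.

A \emph{down step} follows an arc that leaves a point of $X$ and carries flow. It lowers $\psi$ by the cost of the arc. An \emph{up step} goes from $a$ to $a'\in X$ with $\psi(a')=\psi(a)+d(a,a')$. From every point, some sequence of steps reaches a zero of $\psi$. Otherwise we could lower $\psi$ slightly on the reachable set $Y$. This keeps $\psi$ feasible, and it keeps $\psi$ optimal because no flow leaves $Y$ and so $\Delta(Y)\le0$.

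Call $p$ a \emph{peak} if $\rho_p:=\psi(p)>0$ and $\psi(v)\le\psi(p)+d(v,p)/2$ for all $v$. We claim that the flow on arcs with tails in $B(p,\rho_p)$ costs at least $\rho_p/4$. Follow a simple path of steps from $p$ until it first reaches a zero of $\psi$ or leaves this ball. Let $\ell^\uparrow$ and $\ell^\downarrow$ be the total lengths of its up and down steps. If it reaches a zero, then $\ell^\downarrow\ge\rho_p$. Otherwise it ends at some $a$ with $\ell^\uparrow+\ell^\downarrow\ge d(p,a)>\rho_p$, and
\[
\ell^\uparrow-\ell^\downarrow=\psi(a)-\psi(p)\le(\ell^\uparrow+\ell^\downarrow)/2 .
\]
So $\ell^\downarrow\ge\rho_p/4$. The down steps use distinct arcs, each carrying at least one unit, which proves the claim.

Scan the peaks by decreasing $\rho_p$, and choose $p$ if $d(p,p')>\rho_p+\rho_{p'}$ for all chosen $p'$. By the claim, the chosen peaks have $\sum\rho_p\le4M$.

If $\psi(v)>0$, a maximizer $q$ of $\psi(\cdot)-d(v,\cdot)/2$ is a peak with $\rho_q\ge\psi(v)$ and $d(v,q)\le2\rho_q$. Hence some chosen $p$ has $\rho_p\ge\psi(v)$ and $d(v,p)\le4\rho_p$. So $\psi$ is the maximum, over the chosen $p$, of the functions $\min\{\psi,\rho_p,(5\rho_p-d(\cdot,p))^+\}$. By \eqref{eq:max}, $\ip\psi\mu\le M/2$. Therefore $M=\ip\psi\Delta\le M/2+N_h(\Delta-\mu)$.
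\end{proof}

\section{Atoms, Hubs and Levels}\label{sec:atoms}

We now work in the setting of Theorem~\ref{thm:core}, and write $\vol=\ip dx$. To \emph{identify} two points means to set their distance to $0$ and take shortest paths. The \emph{price} of this operation is their distance just before it.

An identification can be undone at its price. Take an optimum routing of $w+s-z$ after the identification, and consider the net amount that crosses the new link. Cancel its integer part by moving facilities between the two points, and route the rest directly. This preserves $z(V)$ and adds at most the price to the cost.

This section proves the following lemma.

\begin{lemma}\label{lem:regular}
We can find either an inequality as in Theorem~\ref{thm:core}(i), or the following objects:
\begin{itemize}[itemsep=0pt,topsep=3pt]
\item identifications of points of $V\setminus I$, of total price $\Pi$, giving a pseudo-metric $d'$;
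\item a set $P\subseteq V\setminus I$ and a linear function $\Phi_1$ of $(f,s|_{V\setminus I})$;
\item a decomposition $w=z^0+\nu+\xi$ with $z^0\in\Z^V$, where $z^0=\kappa$ and $\xi=0$ on $I$.
\end{itemize}
With respect to $d'$, they satisfy:
\begin{properties}
\item $\Pi+\lambda|P|+\Phi_1(x,\bar s)=O(\vol)$;
\item $\|\xi\|,\|-\xi\|\le\Phi_1(f,s)$ for every solution $(z^*,f,s)$;
\item for the constant cap $h=t/32$, the vector $-\nu$ is $h$-light on $V\setminus I$, and $\nu-\one_P$ is $h$-light on $V$.
\end{properties}
\end{lemma}

\subsection{The Clustering Procedure}

Throughout, $d$ is the original metric and $d'$ the current one. Distances refer to $d'$ unless we say otherwise, and $d_e$ is the original length of an edge $e$.

We maintain a partition of $V\setminus I$ into \emph{atoms}. An atom $A$ has a center $c_A$ and a width $\delta_A$, and all its points are within $\delta_A$ of $c_A$. The distance between atoms is the distance between their centers. Some atoms are \emph{active}, and a \emph{hub} is a maximal family of active atoms at mutual distance $0$. Initially the atoms are inactive singletons of width $0$.

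Let $X$ be a family of atoms and $h$ a cap on $X$. Extend $h$ to the points of $V$, with value $0$ outside these atoms. For an edge $e$, let $\ell_e$ be the distance between the atoms containing its ends if both are in $X$, and $\infty$ otherwise. Define
\[
\Lambda_{X,h}(f,s)=\sum_{e=ab}f_e\min\{\ell_e,\max(h(a),h(b))\}+\sum_{a}h(a)s_a .
\]
Let $\load(A,\rho)$ be $\Lambda_{X,h}(x,\bar s)$, where $X$ consists of all current atoms, and $h$ equals $\rho$ on the atoms within $5\rho$ of $A$ and $0$ elsewhere. Let
\[
\gap(A,A')=\big(d'(A,A')-2\delta_A-2\delta_{A'}\big)^+ .
\]
This is at most $d_e$ for every edge $e$ between $A$ and $A'$. The \emph{length} of a sequence of atoms is the sum of the gaps between consecutive terms. We write $\partial U$ for the set of edges with exactly one end in $U$.

Let $r_0$ be the largest scale that is at most $1/20$ of the least positive distance in $d$. We run one phase for each scale $r=r_0,32r_0,\dots,t$. At the start of phase $r$ all widths are at most $r$.

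\begin{description}[itemsep=2pt,topsep=3pt]
\item[Step 1 (activate).] While some atom $A$ is at distance at least $20r$ from all active atoms and has $\load(A,r)>\gamma r$, activate $A$.
\item[Step 2 (connect).] Apply the following rules as long as possible, giving priority to the first.
\begin{itemize}[itemsep=0pt,topsep=0pt]
\item If two hubs are within $100r$, identify a center of one with a center of the other.
\item Suppose a sequence $A_0,\dots,A_m$ of length at most $r$ starts within $20r$ of a hub $H$ and ends farther than $30r$ from $H$. Take one with the least $m$. Activate $A_1,\dots,A_m$, and identify their centers, in this order, with a center of $H$.
\end{itemize}
\item[Step 3 (close).] For each hub $H$ and $\tau\in[0,r]$, let $U_\tau$ be the set of atoms reached by sequences of length at most $\tau$ that start within $20r$ of $H$. Let $U_H$ be a set $U_\tau$ that minimizes $x(\partial U_\tau)$. After fixing all these sets, \emph{close} each hub with $x(\partial U_H)\le\eta$ and $\bar s(U_H)\le\eta$. That is, replace the atoms of $U_H$ by their union, a new inactive atom of width $31r$ whose center is a center of $H$. The other hubs \emph{survive} the phase.
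\end{description}

After Step 2 the hubs are more than $100r$ apart. The set $U_H$ contains all atoms within $20r$ of $H$ and none beyond $30r$. So the sets $U_H$ are disjoint and the new widths are valid.

Two atoms with gap $0$ are never separated by a set $U_H$. Every atom of positive width has $x(\partial A)\le\eta$. Identified points always lie in a common hub or a common atom, so an inactive atom is at distance at least $20r_0$ from every other atom.

Let $n_r$ be the number of hubs after Step 1 of phase $r$. Let $\Sigma=\sum_rrn_r$, and let $W$ be the total width of all atoms ever created. Then $W\le31\Sigma$.

\begin{lemma}\label{lem:waste}
We have $\Pi\le720\Sigma$. Moreover, there is a set $Z\subseteq V\setminus I$ with $\bar s(Z)\le5\eta\Pi/\lambda$ and the following property. If a subset of $V\setminus I$ has $d'$-diameter at most $\lambda/10$ at some time, then either its $\bar s$-mass is at most $\eta$ or it is contained in $Z$.
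\end{lemma}

\begin{proof}
The first rule of Step 2 costs at most $100\Sigma$ in total. Consider the second rule. By minimality, $A_1,\dots,A_m$ are distinct and lie at distance between $20r$ and $35r$ from $H$, so they were inactive. Let $S$ be their total width. The consecutive distances along the sequence sum to more than $10r$ and to at most $3r+4S$. Hence $S>7r/4$, and the price is at most $23r+4S\le20S$. No atom is activated twice, so $\Pi\le100\Sigma+20W\le720\Sigma$.

Realize each identification by a path of original edges, reusing earlier edges for free. This gives an edge set $J$ of $d$-length at most $\Pi$. The pseudo-metric $d_J$, in which the edges of $J$ have length $0$, is at most $d'$ at all times. Let $Z$ be the set of $v\notin I$ for which some $v'$ has $d_J(v,v')\le\lambda/10$ and $d(v,v')>\lambda$. A set as in the statement that contains a point $v\notin Z$ lies in the $d$-ball $B(v,\lambda)$, and so has mass at most $\eta$.

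For $v\in Z$, the edges of $J$ with an end in the $d$-ball $B(v,\lambda/2)$ have total length at least $2\lambda/5$. So a maximal subset of $Z$ with pairwise $d$-distances above $\lambda$ has at most $5\Pi/\lambda$ points. The $d$-balls of radius $\lambda$ around them cover $Z$.
\end{proof}

\begin{lemma}\label{lem:charge}
$\Sigma=O(\vol)$. Hence $W$, $\Pi$ and $\lambda\bar s(Z)$ are $O(\vol)$.
\end{lemma}

\begin{proof}
Let $a_r$ atoms be activated in Step 1 of phase $r$, and let $b_r$ hubs survive that phase. Then $\Sigma\le\sum_rra_r+32\sum_rrb_r$. Call an edge \emph{short} in phase $r$ if $d_e<r$, and \emph{long} otherwise. By Lemma~\ref{lem:waste}, $\sum_rr\,\bar s(Z)\le2t\bar s(Z)\le\eta\Sigma/1000$.

\emph{Activations.} Suppose $A$ is activated in Step 1 of phase $r$, and let $Q$ be the union of the atoms within $5r$ of $A$. Consider a short edge between different atoms that has an end in $Q$. Its $\ell_e$ is at most $d_e$ plus the two widths, so both atoms are within $8r$ of $A$. Therefore
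\[
\gamma r<\sum_ex_e\min\{d_e,r\}+\eta\sum_{A':\,d'(A,A')\le8r}\delta_{A'}+r\big(\eta+\bar s(Q\cap Z)\big),
\]
where $e$ ranges over the edges that have an end in $Q$ and are not inside an atom.

From now on, the atoms within $8r$ of $A$ stay that close to a hub until they are all merged into one atom. Later activations in Step 1 of any phase $r'$ occur at least $20r'$ from every hub. So each atom and each short edge is charged at most once overall. The sets $Q$ of one phase are disjoint, so a long edge is charged at most twice per phase. An edge thus contributes at most $4x_ed_e$ in total, and
\[
(\gamma-\eta)\sum_rra_r\le4\vol+31\eta\Sigma+\eta\Sigma/1000 .
\]

\emph{Survivals.} Suppose $H$ survives phase $r$. If $\bar s(U_H)>\eta$, then $U_H\subseteq Z$. Otherwise $x(\partial U_\tau)>\eta$ for every $\tau\in[0,r]$. Integrating over $\tau$ gives $\eta r\le\sum_ex_e\min\{d_e,r\}$, summed over the edges cut by some $U_\tau$.

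A short edge in this sum has both its atoms within $33r$ of $H$. In each later phase $r'$ they are within $20r'$ of one hub, until they are merged. So this edge is never charged again. As before,
\[
\eta\sum_rrb_r\le4\vol+\eta\Sigma/1000 .
\]
Since $\gamma=250\eta$, the two bounds give $\Sigma\le O(\vol)+\Sigma/2$.
\end{proof}

Call a pair $(A,\rho)$ \emph{exposed} in phase $r$ if $\rho\in[r_0,r]$ is a scale and $A$ is at distance at least $20\rho$ from all active atoms.

\begin{lemma}\label{lem:exposed}
From the end of Step 1 to the end of each phase, every exposed pair has $\load(A,\rho)\le(\gamma+\eta)\rho$.
\end{lemma}

\begin{proof}
An atom within $20\rho$ of a hub is merged when that hub closes. So a pair first falls under the lemma in one of two ways. It may do so at the end of Step 1 of phase $\rho$, when its load is at most $\gamma\rho$. Or it may do so when $A$ is created in a phase $r\ge\rho$. Then no other atom is within $20r$ of $A$, and the load is at most $2\eta\rho$.

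Identifications do not change the load of a pair that stays exposed. They involve only active centers, which are at least $15\rho$ from every atom within $5\rho$ of $A$.

Now suppose a set $U_H\not\ni A$ is merged into an atom $D$ in phase $r$. The new center is more than $20r$ from $A$. So the load can increase only through edges of $\partial U_H$ that had an end within $5\rho$ of $A$ and had $\ell_e<\rho$. The increase is at most $\eta\rho$, and it requires $U_H$ to contain an atom within $6\rho$ of $A$.

This happens at most once. The other sets of phase $r$ are too far away. In later phases, every atom within $6\rho$ of $A$, including $A$ itself, is within $42r\le2\delta_D$ of $D$. All these atoms have gap $0$ to $D$. So a later set that contains any of them, or contains $D$, also contains $A$.
\end{proof}

\subsection{Testing the Levels}

Each set $U_H$ that is closed forms a \emph{level}, taken with the distances and active atoms at the start of that Step 3. The atoms left at the end form the \emph{top level}, with $r=t$. Every atom belongs to exactly one level.

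On a level $X$ of phase $r$, let $h(A)=0$ for active $A$. For inactive $A$, let $h(A)$ be the largest scale $\rho\le r$ for which $(A,\rho)$ is exposed. Let $\mu_A$ be $w(A)$ minus a nearest integer.

For every level, every $A$ and every scale $\rho\in[r_0,h(A)]$, we test by linear programming whether
\[
|\ip\psi\mu|\le\zeta_1\rho\qquad\text{for all $\rho$-bumps $\psi$ at $A$ in $X$.}
\]
At scales up to $r_0$, a bump at an inactive atom is supported on that atom. So the test at $r_0$ covers all smaller scales.

\begin{lemma}\label{lem:test}
Let $X$ be a level.
\begin{properties}
\item If $h'$ is a cap such that $\mu$ and $-\mu$ are $h'$-light, then $N_{h'}(\pm\mu)\le3\Lambda_{X,h'}(f,s)$ for every solution $(z^*,f,s)$.
\item If a test fails, we obtain an inequality as in Theorem~\ref{thm:core}(i).
\end{properties}
\end{lemma}

\begin{proof}
Let $\Delta_A=z^*(A)-w(A)+\mu_A$, which is an integer. Given a Lipschitz $\psi$ on $X$ with $0\le\psi\le h'$, extend it to $V$ as we extended caps. Then \eqref{eq:flow} gives $|\ip\psi{\mu-\Delta}|\le\Lambda_{X,h'}(f,s)$. By Lemma~\ref{lem:light},
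\[
N_{h'}(\pm\mu)\le N_{h'}(\pm\Delta)+\Lambda_{X,h'}(f,s)\le3\Lambda_{X,h'}(f,s).
\]

For (b), take a failed test $(A,\rho)$ of $X$ with the least $\rho$, and a bump $\psi$ that fails it. Let $h'$ equal $\rho$ on the atoms of $X$ within $5\rho$ of $A$, and $0$ elsewhere. Passing from all atoms to $X$ adds at most $\eta\rho$ to the load. So Lemma~\ref{lem:exposed} gives
\[
\Lambda_{X,h'}(x,\bar s)\le(\gamma+2\eta)\rho<2\gamma\rho .
\]
We claim that every solution has $\Lambda_{X,h'}(f,s)\ge2\gamma\rho$.

If $\rho=r_0$, then $|\mu_A|>\zeta_1$, and $\Lambda_{X,h'}(f,s)=\rho\,(f(\partial A)+s(A))\ge\rho|\mu_A|$.

If $\rho>r_0$, the support of $h'$ is at least $15\rho$ from the active atoms, so $h'/32\le h$. By the choice of $\rho$, both $\mu$ and $-\mu$ are $(h'/32)$-light. Applying (a) with the function $\psi/32$ gives $\zeta_1\rho/32\le3\Lambda_{X,h'}(f,s)$. This is the claim, since $\zeta_1=192\gamma$.
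\end{proof}

\subsection{Moving of Demands}

Assume that all tests pass, so that $\pm\mu$ is $h$-light on every level. We finish the proof of Lemma~\ref{lem:regular}.

In a level that was merged into an atom $D$, we move $\mu_A$ from each $c_A$ to $c_D$. These amounts add up to $\mu_D$ modulo $1$.

On the top level we use a smooth cutoff. Let $P$ contain one center $c_H$ of each remaining hub $H$, and let
\[
\chi(A)=\min\big\{1,\ (d'(c_A,P)/t-25)^+\big\},
\]
with $\chi=1$ if $P$ is empty. For each $A$ within $26t$ of a hub $H$, move $(1-\chi(A))\mu_A$ from $c_A$ to $c_H$.

Let $\xi$ be the sum of all these moves, counted positively at their origins. Define $\nu$ to be $\chi(A)\mu_A$ at the top-level centers outside $P$. At $c_H$, let it be the fractional part, in $[0,1)$, of the total moved there in the top level. On $I$ let it be $w-\kappa$, and elsewhere let it be $0$. Then $z^0=w-\nu-\xi$ is integral.

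\emph{Property (b).} Let $\phi$ be Lipschitz for the final $d'$. It is then Lipschitz for every earlier $d'$.

A closed level contributes $\ip g\mu$ to $\ip\phi\xi$, where $g(A)=\phi(c_A)-\phi(c_D)$. The function $g$ is Lipschitz, and $|g(A)|\le d'(c_A,c_D)\le640h(A)$. Splitting $g$ into its positive and negative parts, Lemma~\ref{lem:test}(a) gives $|\ip g\mu|=O(\Lambda_{X,h}(f,s))$.

The top level contributes $\ip g\mu$, where $g(A)=(1-\chi(A))(\phi(c_A)-\phi(c_H))$ within $26t$ of a hub $H$, and $g=0$ elsewhere. This function is $27$-Lipschitz. It satisfies $|g|\le640h'$, where $h'$ equals $h$ within $26t$ of $P$ and $0$ elsewhere. So $|\ip g\mu|=O(\Lambda_{X,h'}(f,s))$. Let $\Phi_1$ be the sum of these bounds over all levels.

\emph{Property (a).} We evaluate $\Phi_1$ at $(x,\bar s)$. An edge joins two different atoms of the same level at most once. It then has $\ell_e$ at most $d_e$ plus their widths. Such edges therefore contribute $O(\vol+\eta W)$.

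The boundary edges and the waste of a level closed in phase $r$ contribute $O(\eta r)$, which sums to $O(W)$. On the top level, edges to $I$ contribute $O(\vol)$. The waste there contributes $O(t(\eta|P|+\bar s(Z)))$ by Lemma~\ref{lem:waste}. Finally $t|P|\le\Sigma$, so Lemma~\ref{lem:charge} gives (a).

\emph{Property (c).} Let $\psi$ be a $\rho$-bump on $V$, with $\rho\le t/32$. Suppose its support contains a top-level center $c_A$ with $\chi(A)>0$. Then $h(A)=t$, and the support avoids $P$ and $I$. The function $\psi\chi/2$ is a $32\rho$-bump at $A$ in the top level. So $|\ip\psi\nu|\le64\zeta_1\rho=\zeta\rho$.

Otherwise the support contains at most one point where $\nu$ or $\one_P$ is nonzero, and that point is in $P\cup I$. On $P$ we have $0\le\nu<1$, and on $I$ we have $\nu\le\zeta$. This gives (c), and proves Lemma~\ref{lem:regular}.

\section{Opening the Remaining Facilities}\label{sec:local}

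We complete the proof of Theorem~\ref{thm:core}, using the output of Lemma~\ref{lem:regular}. In this section all distances refer to $d'$. Let $t_1=t/32$ and $\nu'=\nu-\one_P$. For $A\subseteq V$ define
\[
F(A)=\sup\{\ip\phi{\nu'}:\ \phi\ge0\text{ is Lipschitz and vanishes on }A\}.
\]
This is the least cost of moving the positive part of $\nu'$ into its negative part and into sinks of unlimited capacity at the points of $A$.

We first show that it is enough to add facilities to $z^0$.

\begin{lemma}\label{lem:add}
Let $(z^*,f,s)$ be a solution and let $G=\ip df+\Phi_1(f,s)$. There is a set $O\subseteq V$ with
\[
|O|\le\cnt(z^*)-z^0(V)+O(G/\lambda),\qquad F(O)\le3G,\qquad\beta(I\setminus O)=\pen(z^*).
\]
\end{lemma}

\begin{proof}
Let $\Delta=z^*-z^0$, so that $\|\nu-\Delta\|\le G$. On $V\setminus I$ with the cap $h=t_1$, Lemmas~\ref{lem:regular}(c) and~\ref{lem:light} give $N_h(-\Delta)\le2N_h(\nu-\Delta)\le2G$.

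Take an integral optimum flow for the supplies $-\Delta$, in the network from the proof of Lemma~\ref{lem:light}. For $v\notin I$, let $\Delta'_v\ge0$ be the flow on the arc from the ground to $v$. On $I$ let $\Delta'=\max\{\Delta,0\}$. Then $\|\Delta-\Delta'\|\le2G$. At most $2G/t_1$ units enter the ground, so $\Delta'(V\setminus I)\le\Delta(V\setminus I)+2G/t_1$.

If $v\in I$ has $\Delta_v<0$, then $\nu_v-\Delta_v\ge\zeta|\Delta_v|$. The function that is $\lambda$ at these points and $0$ elsewhere is Lipschitz. So these $|\Delta_v|$ sum to at most $G/(\zeta\lambda)$.

Let $O$ be the support of $\Delta'$. The bound on $|O|$ and the equality of the penalties follow, and $F(O)\le\|\nu-\Delta'\|\le3G$.
\end{proof}

Next we show that unlimited sinks can be replaced by real facilities.

\begin{lemma}\label{lem:overflow}
There is an absolute constant $C_1$ such that, given $A\subseteq V$ with $F(A)<\infty$, we can find an integer vector $y\ge\one_A$ with
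\[
\lambda y(V)+\|\nu'-y\|\le\lambda|A|+C_1F(A).
\]
\end{lemma}

\begin{proof}
If $A$ is empty, take $y=0$. Otherwise let $F'$ be the supremum of $\ip\phi{\nu'-\one_A}$ over Lipschitz $\phi\ge0$ with $\phi\le t_1$ on $A$. For such $\phi$, write
\[
\phi=\min\{\phi,2d'(\cdot,A)\}+\max_{a\in A}\big(\phi-2d'(\cdot,a)\big)^+ .
\]
The first term contributes at most $2F(A)$ to $\ip\phi{\nu'}$. The function indexed by $a$ is $3$-Lipschitz and at most $(\phi(a)-d'(\cdot,a))^+$. So by \eqref{eq:max}, the second term contributes at most $\phi(A)$. Hence $F'\le2F(A)$.

By duality, $F'$ is the least value of $t_1o(A)$ plus the cost of routing $\nu'+s-\one_A-o$, over waste $s\ge0$ and overflow $o\ge0$ supported on $A$. Fix an optimum. If $o_a>0$, then $s$ vanishes on $B(a,t_1/2)$, since otherwise we could reduce both at a profit.

Let $A'$ be a maximal subset of the support of $o$ with pairwise distances above $t_1$. Put $\rho=t_1/32$ and $\psi=\sum_{a\in A'}(\rho-d'(\cdot,a))^+$. This function is Lipschitz and each term is a $\rho$-bump. So
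\[
F'\ge\ip\psi{\one_A+o-s-\nu'}\ge(1-\zeta)\rho|A'| .
\]
Move each overflow to a point of $A'$ within distance $t_1$, round the totals up, and add them to $\one_A$ to get $y$. Then $\|\nu'-y\|\le F'$, and $y(V)\le|A|+F'/t_1+|A'|=|A|+O(F(A)/\lambda)$.
\end{proof}

We choose $A$ by local search on
\[
\Psi(A)=\tfrac\lambda2|A|+C_1F(A)+\beta(I\setminus A).
\]
Start from $A=V$. Add, drop or swap one point as long as this lowers $\Psi$ by at least $\lambda/(8|V|)$. There are at most $4|V|^2$ steps.

\begin{lemma}\label{lem:search}
The final set $A$ satisfies, for every $O\subseteq V$,
\[
\lambda|A|+C_1F(A)+\beta(I\setminus A)\le\lambda\big(|O|+\tfrac12\big)+5C_1F(O)+2\beta(I\setminus O).
\]
\end{lemma}

\begin{proof}
Assume $F(O)<\infty$. Let $\pi(o)$ be a point of $A$ nearest to $o\in O$, with $\pi(o)=o$ for $o\in A$. Let $A_0$, $A_1$ and $A_2$ be the points of $A$ with no, one, and at least two preimages. Let $O_2=\pi^{-1}(A_2)$. (If $A$ is empty, let $O_2=O$.) Consider the following moves: swap each point of $A_1$ with its preimage, add each point of $O_2$, and drop each point of $A_0$, counting each drop twice. There are at most $3|V|$ moves, so their changes to $\Psi$ sum to at least $-\lambda/2$.

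Since $|O_2|\ge2|A_2|$, the changes to $|A|$ sum to $|O_2|-2|A_0|\le2(|O|-|A|)$. Each point of $O\setminus A$ is added once. Only points outside $O$ are removed, each at most twice. So the changes to the penalty sum to at most $2\beta(I\setminus O)-\beta(I\setminus A)$.

It remains to show that the changes to $F$ sum to at most $5F(O)-F(A)$. Take optimum transports for $A$ and $O$, treating the sinks of $A$ and of $O$ as distinct nodes. Decompose their difference conformally into alternating cycles and alternating paths between sinks. Applying any subfamily to the transport for $A$ respects the capacities of the negative part of $\nu'$. Sinks of $A$ only start paths, and sinks of $O$ only end them.

For a member $p$ of the decomposition, let $a_p$ be the cost that it removes and $b_p$ the cost that it adds. Then $\sum_pb_p\le F(O)$. If $p$ does not end in $O$, then $a_p\le b_p$ by optimality for $A$. Hence the paths that end in $O$ have $\sum(b_p-a_p)\le F(O)-F(A)$.

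For a move that adds $o$, removes $a$, or does both, apply all paths that end at $o$ and all paths that start at $a$. Suppose a path from $a$ ends at a point $o'\in O$ that the move does not add. Forward its flow to $\pi(o')$, which differs from $a$. Since $d'(o',\pi(o'))\le d'(o',a)$, the forwarding costs at most $a_p+b_p$.

So a path that ends at the added point changes the cost by $b_p-a_p$, and every other applied path changes it by at most $2b_p$. Each point of $O$ is added in one move, and each point of $A$ is removed in at most two. The total is at most $F(O)-F(A)+4F(O)$.
\end{proof}

Let $z=z^0+\one_P+y$, with $y$ from Lemma~\ref{lem:overflow}, and undo the identifications in reverse order. Before undoing them we have $w-z=\nu'-y+\xi$. Undoing them adds at most $\Pi$ to the cost and does not change $z$ on $I$. There $z\ge\kappa$ and $\pen(z)\le\beta(I\setminus A)$. Lemmas~\ref{lem:add}--\ref{lem:search} now give Theorem~\ref{thm:core}(ii), with $\Phi(f,s)$ a constant multiple of
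\[
\ip df+\Phi_1(f,s)+\Pi+\lambda|P| .
\]
By Lemma~\ref{lem:regular}(a), $\Phi(x,\bar s)=O(\vol)$. This finishes the proof of Theorem~\ref{thm:core}.

\section{Obtaining the Final Solution}\label{sec:final}

We return to a uniform instance, and let $\opt=\min\{\cost(z):z\in\Z^V,\ z(V)\le k\}$. Then $u\cdot\opt\le\OPT$. If $\opt=0$, then $z=\lceil w\rceil$ is optimal, so we assume $\opt>0$.

\subsection{Instances with Little Waste}

\begin{lemma}\label{lem:tight}
If $w(V)\le k\le w(V)+2$, we can find $z$ with $z(V)\le k$ and $\cost(z)=O(\opt)$.
\end{lemma}

\begin{proof}
Guess $\lambda\in[\opt,2\opt]$. Attach to each $v\in V$ a new pendant point of weight $0$ at distance $\lambda$. Let $I$ be the set of pendants, with zero penalties. In an optimum solution, move all the waste, which is at most $2$, to the pendants. This gives a solution $(z^*,f^*,s^*)$ with $\ip d{f^*}\le3\lambda$ and with $s^*=0$ outside $I$.

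We run round-or-cut with unknown point $f^*$. For a query $x\ge0$ with $\ip dx\le3\lambda$, apply Theorem~\ref{thm:core} with $\bar s=0$. In case (i) we have a cut. In case (ii) we succeed if
\[
\lambda\sum_vz_v+\cost(z)\le\lambda\big(k+\tfrac12+3C_0\big).
\]
If this fails, then $\Phi(f^*,0)>3C_0\lambda\ge\Phi(x,0)$, which is a cut.

After a success, move the facilities at each pendant to its point of $V$, which does not increase the cost. Since $z(V)\ge w(V)\ge k-2$, we have $\cost(z)=O(\lambda)$ and $z(V)\le k+O(1)$. Apply Lemma~\ref{lem:sign}, and then repeatedly delete the facility whose removal is cheapest. By Lemmas~\ref{lem:sign} and~\ref{lem:delete}, each of the $O(1)$ deletions costs at most $4\opt$.
\end{proof}

Let $U\subseteq V$ have diameter at most $R$. For $z\in\Z^U$ define
\[
\cost_U(z)=\max\{\ip\psi{w|_U-z}:\ \psi:U\to[0,R]\text{ is Lipschitz}\}.
\]
Let $\opt_U(j)$ be its minimum subject to $z(U)=j$. This is non-increasing in $j$, and $\opt_U(j)\le\opt_U(j+1)+R$.

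For $0\le j\le w(U)+2$ we can approximate $\opt_U(j)$ within an absolute constant $C_2\ge1$. If $j\ge w(U)$, then $\cost_U$ is the usual cost of the instance on $U$, and Lemma~\ref{lem:tight} applies. If $j<w(U)$, first delete arbitrary clients of total weight $w(U)-j$. This lowers every cost by an amount between $0$ and $R(w(U)-j)$. The choice $\psi\equiv R$ shows that this amount is at most $\opt_U(j)$.

\subsection{The Lagrangian Problem}

We now remove the hypothesis on the waste from Theorem~\ref{thm:core}. Where the waste is dense, closing facilities gains enough to pay for moving it. Elsewhere it lies in small regions, which we solve separately and treat as isolated points.

\begin{lemma}\label{lem:lagrange}
There is an absolute constant $C_3$ such that, given $\lambda>0$ and $\Gamma\ge\opt$, we can find $z\in\Z^V$ with
\[
\lambda z(V)+\cost(z)\le\lambda\big(k+\tfrac12\big)+C_3\Gamma .
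\]
\end{lemma}

\begin{proof}
Fix an optimum solution $(z^*,f^*,s^*)$. We run round-or-cut with unknown point $(f^*,s^*)$ and a query $(x,\bar s)\ge0$ with $\ip dx\le\Gamma$. Let
\[
M=\lceil2(C_0+1)/\eta\rceil,\qquad L=48M\max\{C_0,C_2\},\qquad r=\lambda/L,\qquad R=24Mr .
\]
Thus $2C_0R\le\lambda$ and $2C_2R\le\lambda$.

\emph{Pieces.} Let $Y=\{v:\bar s(B(v,r))>\eta\}$, and link two points of $Y$ if they are within $5r$. For $\tau\in[r,2r]$, the $\tau$-neighborhood of each connected component is a \emph{piece}. Distinct pieces are more than $r$ apart. An edge is \emph{cut} if some piece contains exactly one of its ends. For uniformly random $\tau$ this has probability at most $d_e/r$. So we can choose $\tau$ with $x(\mathrm{cut})\le\Gamma/r$.

A piece is \emph{small} if its diameter is at most $R$, and \emph{large} otherwise. Let $N$ be the union of the large pieces. In the component of each large piece, choose a maximal set with pairwise distances above $20Mr$. Let $Q$ be the union of these sets. Every $v\in N$ is within $R$ of a point $q(v)\in Q$ in the same piece.

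The component of a point $q\in Q$ reaches farther than $10Mr$ from $q$. So for each $0\le i<M$, it has a point at distance in $[10ir,10ir+5r]$ from $q$. The $r$-balls around these points are disjoint, lie in the piece, and lie in $B(q,10Mr)$. Therefore
\begin{equation}\label{eq:dense}
\bar s(N)\ge M\eta|Q|\ge2(C_0+1)|Q| .
\end{equation}

\emph{A new instance.} Call a point \emph{outer} if it is in no piece. Replace each small piece $U$ by one of its points, with weight $w(U)$. For each $q\in Q$, add a copy $q'$ of $q$ with weight $0$. For distinct points $a,b$ of the new instance, let
\[
\tilde d(a,b)=d(a,b)+
\begin{cases}
0&\text{if $a,b\in N$ lie in the same piece,}\\
\min\{\lambda,Ld(a,b)\}&\text{if $a$ and $b$ are outer,}\\
\lambda&\text{otherwise.}
\end{cases}
\]
This is a metric. Let $I$ consist of the small pieces and the copies $q'$.

For a small piece $U$, let $\kappa=\lceil w(U)-\zeta\rceil$. For $j\in\{\kappa,\kappa+1\}$, compute $z^{U,j}$ with $j$ facilities and $c_{U,j}:=\cost_U(z^{U,j})\le C_2\opt_U(j)$. By adding a facility to $z^{U,\kappa}$ if necessary, we may assume $c_{U,\kappa+1}\le c_{U,\kappa}$. Give $U$ the penalty $c_{U,\kappa}-c_{U,\kappa+1}$. The copies have penalty $0$.

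Define an affine map $\mathcal T$ on pairs $(f,s)$ as follows. Project $f$ to the new instance. Add capacity $s_v$ on the edge from $v$ to $q(v)$ for each $v\in N$, and capacity $1$ on each edge $qq'$. Keep $s$ on the outer points, and set it to $0$ on $N$.

Then $\mathcal T(f^*,s^*)$ comes from a solution of the new instance. To obtain that solution, gather the waste of $N$ at $Q$, cancel its integer parts by lowering $z^*$, and move the fractional parts to the copies. Write $m_U=(z^*(U)-\kappa-1)^+$. The resulting vector $\tilde z^*$ has
\begin{equation}\label{eq:count}
\cnt(\tilde z^*)\le k-s^*(N)+|Q|-\sum_Um_U .
\end{equation}

The pair $\mathcal T(x,\bar s)$ meets the hypothesis of Theorem~\ref{thm:core}. Indeed, its waste vanishes on $N$, and outside $I$ the $\tilde d$-ball of radius $\lambda$ around an outer point lies within its $d$-ball of radius $r$. The edge part of $\mathcal T(x,\bar s)$ has $\tilde d$-cost at most
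\begin{equation}\label{eq:volume}
(1+L)\Gamma+(\lambda+2R)\,x(\mathrm{cut})+R\bar s(N)+\lambda|Q|=O(\Gamma)+R\bar s(N)+\lambda|Q| .
\end{equation}
Apply the theorem. In case (i), composing the inequality with $\mathcal T$ gives a cut. So suppose it returns $\tilde z$ and $\Phi$.

\emph{Lifting the solution.} Move the facilities at each $q'$ to $q$. On a small piece $U$, use $z^{U,\kappa}$ if $\tilde z_U=\kappa$. Otherwise use $z^{U,\kappa+1}$ and place any remaining facilities anywhere in $U$. Call the result $z$.

Given a Lipschitz $\phi\ge0$ on $V$, assign the value $\min_U\phi$ to each small piece $U$ and the value $\phi(q)$ to each $q'$. The resulting function is Lipschitz for $\tilde d$, since $2R\le\lambda$. Also $\phi-\min_U\phi$ maps $U$ into $[0,R]$. Hence
\[
\cost(z)\le\cost_{\tilde d}(\tilde z)+\pen(\tilde z)+\sum_Uc_{U,\kappa+1}.
\]

By \eqref{eq:flow}, $\cost_U(z^*|_U)\le\sum_{e\subseteq U}d_ef^*_e+Rf^*(\partial U)$. Therefore
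\[
2\pen(\tilde z^*)+\sum_Uc_{U,\kappa+1}\le2C_2\sum_U\big(\cost_U(z^*|_U)+Rm_U\big)\le2C_2\big(\ip d{f^*}+2Rf^*(\mathrm{cut})\big)+\lambda\sum_Um_U .
\]
Combining these bounds with Theorem~\ref{thm:core}(ii) and \eqref{eq:count} gives
\[
\lambda z(V)+\cost(z)\le\lambda\big(k+\tfrac12\big)+\Phi'(f^*,s^*),
\]
where $\Phi'$ is the affine function
\[
\Phi'(f,s)=\Phi(\mathcal T(f,s))+\lambda\big(|Q|-s(N)\big)+2C_2\big(\ip df+2Rf(\mathrm{cut})\big).
\]
By \eqref{eq:volume}, \eqref{eq:dense} and $2C_0R\le\lambda$,
\[
\Phi'(x,\bar s)\le O(\Gamma)+(C_0+1)\lambda|Q|-\tfrac\lambda2\bar s(N)\le C_3\Gamma
\]
for an absolute constant $C_3$. If $z$ meets the bound of the lemma, we succeed. Otherwise $\Phi'(f^*,s^*)>C_3\Gamma\ge\Phi'(x,\bar s)$, and we have a cut.
\end{proof}

\subsection{Opening At Most $k$ Facilities}

Guess $\Gamma\in[\opt,2\opt]$, and let $z_\lambda$ be the output of Lemma~\ref{lem:lagrange}. If $z_\lambda(V)=k+e$ with $e\ge1$, then
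\[
\cost(z_\lambda)\le C_3\Gamma\qquad\text{and}\qquad\lambda e\le2C_3\Gamma .
\]
Start from $\lambda=\Gamma/(k+1)$, and double $\lambda$ until $z_\lambda(V)\le k$. This takes $O(\log(k+1))$ steps.

If it happens at the first value, then $\cost(z_\lambda)\le(C_3+1)\Gamma$. Otherwise, write $z_{\lambda/2}(V)=k+e$ and $z_\lambda(V)=k-e'$, with $e\ge1$ and $e'\ge0$. Then $\lambda e\le4C_3\Gamma$ and $\cost(z_\lambda)\le C_3\Gamma+\lambda(e'+\frac12)$. Make both vectors nonnegative by Lemma~\ref{lem:sign}. By Lemma~\ref{lem:delete}, we can delete $e$ facilities from the larger one at an extra cost of at most
\[
\frac{4e}{e+e'}\Big(C_3\Gamma+\lambda\big(e'+\tfrac12\big)\Big)\le4(C_3\Gamma+\lambda e)=O(\Gamma).
\]
In both cases, with Lemma~\ref{lem:sign}, we obtain a multiset $O$ of at most $k$ locations with $u\cdot\cost(O)=O(\OPT)$.

It remains to use distinct facilities of $F$. We may assume $|F|>k$, since otherwise opening all of $F$ is optimal. Opening all of $F$ has assignment cost at most $\OPT$. Apply Lemma~\ref{lem:delete} with $S=F$ and $e=|F|-k$. This leaves $k$ distinct facilities that serve all clients within their capacities, at cost at most $\OPT+2u\cdot\cost(O)=O(\OPT)$. This proves Theorem~\ref{thm:uniform}.

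\end{document}
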